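# Semi-neutral Hénon maps of small Jacobian are unstable for every irrational rotation number

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $\lambda=e^{2\pi i\theta}$. The quadratic Hénon maps having a fixed point with eigenvalue $\lambda$ form the family
$$F=F_a:(x,y)\mapsto(x^2+c(a)-ay,\ x),\qquad c(a)=(1+a)x_*-x_*^2,\quad x_*=\tfrac12(\lambda+a/\lambda).$$
The Jacobian is $a$, and the fixed point $(x_*,x_*)$ has eigenvalues $\lambda$ and $a/\lambda$. We use weak $J^*$-stability in the sense of Dujardin and Lyubich [DuL]: no periodic point changes type. It is implied by structural stability on the Julia set.

**Previous results.**

- For rational $\theta$, the family is structurally stable on the Julia set for small $a\ne0$ (Radu–Tanase [RT]).
- For the golden mean, it is not weakly $J^*$-stable at any small $a\neq0$ (Yampolsky–Yang [YY]). I know of no such result for another rotation number.
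- For the golden mean and small $a$, the Siegel disk of $F_a$ is bounded by a topological circle (Gaidashev–Radu–Yampolsky [GRY]). They extend this to eventually periodic $\theta$, conditionally on a hyperbolicity property of renormalization.

The last two results rest on the computer-assisted hyperbolicity of golden-mean renormalization. For general $\theta$, hyperbolicity of renormalization is a conjecture [D, Conjecture 3.5].

**New results.** We remove the arithmetic hypothesis, with a bound on the Jacobian that does not depend on $\theta$.

**Theorem A.** *There is $\epsilon_0>0$ such that, for every irrational $\theta$, the family $(F_a)$ is not weakly $J^*$-stable at any parameter with $0<|a|<\epsilon_0$.*

No linearizability is assumed, so semi-Cremer maps are included. Together with [RT], this shows that the family is stable on a punctured neighbourhood of $0$ if and only if $\theta$ is rational. The main theorem, Corollary 4.5 and Theorem 5.7 of [DuL] now give:

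**Corollary B.** *For every irrational $\theta$, in $\{0<|a|<\epsilon_0\}$, parameters with a homoclinic tangency are dense, parameters with infinitely many sinks are residual, and parameters with disconnected Julia set are dense.*

The proof also extends [GRY].

**Theorem C.** *Suppose that the Siegel disk of $\lambda z+z^2$ is a Jordan domain with the critical point on its boundary. Then for $0<|a|<\epsilon_0$ the linearizing parametrization of the Siegel disk of $F_a$ extends continuously and injectively to the closed disk.*

The hypothesis holds for all $\theta$ of bounded type, and for almost every $\theta$ [PZ].

**Method.** We do not renormalize. A Newton scheme continues the two-sided critical orbit of the quadratic polynomial to $F_a$, holomorphically in $a$ on a full disk around $0$ (§2). Stable curves accumulate on this orbit at distances that do not vanish at $a=0$. Unstable curves accumulate on it at distances that vanish there to high order (§3). The mismatch forces tangencies (§4). This last mechanism is that of [LM] and [YY].

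**Results used.** Besides standard quasiconformal theory [AIM], we use four results. "Universal" means independent of $\theta$.

**(R1)** (Dudko–Lyubich [DL]; see also [DLim, §2.1].) *There is a universal $K$ such that, if the continued fraction of $\theta$ ends in $1$'s, the closed Siegel disk $\overline Z$ of the quadratic polynomial lies in a closed $K$-quasidisk $\hat Z$ with the critical value on $\partial\hat Z$.*

The last clause is read off from the construction. In the notation of [DLim], $\hat Z$ is $\overline Z$ with finitely many fjords filled in. Those of level $m$ stay at combinatorial distance at least $\mathbf M'l_{m+1}$ from the critical points of $f^{q_{m+1}}$, where $\mathbf M'$ is large. The critical value is at distance $l_{m+1}$ from one of these points, so it is not covered.

For bounded type one may instead take $\hat Z=\overline Z$, by Douady–Ghys surgery. The theorems then follow without [DL], with $\epsilon_0$ depending on $\theta$.

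**(R2)** (Mañé [M].) *For irrational $\theta$ the critical point of the quadratic polynomial is recurrent.*

**(R3)** ([DuL]; restated in [BD, Proposition 2.2].) *In a weakly $J^*$-stable dissipative family, the unstable manifold $W^u(p)\simeq\mathbb C$ of a saddle locally carries a holomorphic motion preserving $W^u(p)\cap K^+$.* Here $K^+$ is the set of points with bounded forward orbit.

**(R4)** (A case of Skoda's division theorem [S].) *Let $\Omega$ be a pseudoconvex open subset of a fixed ball in $\mathbb C$ or $\mathbb C^2$. Let $T:\Omega\to\mathbb C^2$ be holomorphic with $M^{-1}\le|T|\le M$. Then there is a holomorphic covector $\ell$ with $\ell\cdot T=1$ and $\|\ell\|_{L^2}\le CM^C$.*

## 1. The quadratic polynomial

Fix an irrational $\theta$. Let $f(z)=z^2+c(0)$ and $\alpha=\lambda/2$. The map $f$ has no attracting cycle, $|c(0)|\le3/4$, and bounded orbits lie in $\overline{\mathbb D}_{3/2}$.

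**Lemma 1.1.** *There are a universal $\kappa>0$ and compact sets $P\subset Q\subset\overline{\mathbb D}_3$, with $0\in P=f(P)$ and $\alpha\in Q$, such that:*

(a) *$|z+z'|\ge\kappa|z|$ for $z,z'\in Q$.*

(b) *Each $w\in\mathbb D_2\setminus Q$ is joined to $\partial\mathbb D_2$ by a $1$-Lipschitz path $\pi$ in $\overline{\mathbb D}_2$ with $\pi(0)=w$ and $d(\pi(t),Q)\ge\kappa(t+d(w,Q))$.*

(c) *If an open disk $B$ meets $P$, $P\not\subset\overline B$, and $n\ge1$, then $f^n(P\setminus B)$ meets $\overline B$.*

*Proof.* First let $\theta$ be as in (R1). Write $\hat Z-f(0)=\psi(\{|z-1|\le1\})$, where $\psi$ is a $K$-quasiconformal map of $\mathbb C$ fixing $0$. Lift $\psi$ to an odd map $\tilde\psi$ with $\tilde\psi(z)^2=\psi(z^2)$. Then $f^{-1}(\hat Z)=\pm\tilde\psi(Q_0)$, where $Q_0$ is the right lobe of $\{|z^2-1|\le1\}$. Since $Z$ is connected and omits $0$, we may choose the sign of $\tilde\psi$ so that $Z\subset\tilde\psi(Q_0)$.

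Put $Q=\tilde\psi(Q_0)\cap\overline{\mathbb D}_3$ and $P=\partial Z$. We have $|z+z'|\ge|z|$ on $Q_0$, so quasisymmetry gives (a). Property (b) is the John property of the exterior of the uniform quasidisk $\tilde\psi(Q_0)$. Property (c) holds because $f^n|_P$ is minimal.

For general $\theta$, take Hausdorff limits along such rotation numbers converging to $\theta$. All the properties pass to the limit. ∎

By (a), $f$ is injective on $Q$. Let $H$ be the largest subset of $Q$ with $f(H)=H$. It is compact and contains $P$ and $\alpha$. Put $c_j=(f|_H)^j(0)\in P$ for $j\in\mathbb Z$.

The next lemma is a version of a lemma of Denker, Przytycki and Urbański [DPU].

**Lemma 1.2.** *For any orbit $z_0,\dots,z_n$ of $f$, the product of all the $|z_j|$ except a smallest one is at least $5^{-n}$.*

*Proof.* Suppose first that $|z_j|\ge|z_n|$ for $0<j<n$, and put $s=\max(|z_0|,|z_n|)>0$. We show by induction on $n$ that
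$$s\prod_{0<j<n}|z_j|\ge5^{-n}.$$
Let $r_j=\max_{|w|\le2s}|f^j(w)-z_j|$, so that $r_1\le5s^2$. Let $j\in[1,n]$ be the first index with $r_j\ge s$ or $|z_j|\le s$. Then $r_j\ge s$, since otherwise $f^j$ maps $\overline{\mathbb D}_{2s}$ into its interior and there is an attracting cycle. For $0<l<j$ we have $r_{l+1}\le3|z_l|r_l$. Hence $s\prod_{0<l<j}|z_l|\ge5^{-j}$. If $j<n$, multiply by the inequality for $z_j,\dots,z_n$.

In general, cut the orbit at a smallest point, then at a smallest later point, and so on. Multiply the inequalities for the pieces. ∎

In particular, for $n\ge1$ and $z\in P$,
$$\prod_{j=1}^n|c_{\pm j}|\ge5^{-n},\qquad\max(|z|,|f^nz|)\ge10^{-n},\qquad|c_{\pm n}|\ge10^{-n}.\tag{1.1}$$

**Lemma 1.3.** $\log|c_{-n}|=o(n)$.

*Proof.* We first show that $\limsup\frac1n\log\max_P|(f^n)'|\le0$. Otherwise $P$ carries an ergodic measure with positive exponent, because $\log|f'|$ is upper semicontinuous. For a typical $z$, the backward orbit $(z_{-n})$ in $P$ is recurrent, $|(f^n)'(z_{-n})|$ grows exponentially, and $\log|z_{-n}|=o(n)$.

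For $z'\in P$ put $d_n=|z_{-n}-z'_{-n}|$. By (a), $d_n\le d_{n-1}/(\kappa|z_{-n}|)$. Therefore
$$d_{n-1}=d_n|z_{-n}+z'_{-n}|\ge d_n\big(2|z_{-n}|-d_{n-1}/(\kappa|z_{-n}|)\big).$$
By induction, $d_n\le2d_0/|(f^n)'(z_{-n})|$ whenever $z'$ lies in a small closed disk $\overline B$ centred at $z$. By recurrence, some $(f|_P)^{-n}$ maps $P\cap\overline B$ into $B$. This contradicts (c).

So for every $\gamma>0$ and $z\in P$ we have $|f^nw-f^nz|\le C_\gamma e^{\gamma n}|w-z|$, as long as the right side is small. Suppose $s=|c_{-n}|<e^{-2\gamma n}$ with $n$ large. Then $f^n$ maps $\overline{\mathbb D}_{2s}$ into the disk about $0$ of radius $5C_\gamma e^{\gamma n}s^2<s$, which is impossible. ∎

Define neighbourhoods of $H$ by
$$N_n=\{z:\ d(f^jz,Q)<10^{j-n}\text{ for }0\le j\le n\}\subset\mathbb D_4 .$$
Directly from the definition,
$$f(N_{n+1})\subset N_n,\qquad d(N_{n+1},\mathbb C\setminus N_n)\ge10^{-n-1}.\tag{1.2}$$
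Let $z\in N_n$ with $n\ge C(l+1)$. Then (a) and (1.1) give $|f^{l-i}z+c_{-i}|\ge\kappa|c_{-i}|/2$ for $1\le i\le l$. Multiplying these inequalities,
$$|z-c_{-l}|\le(10/\kappa)^l\,|f^lz|.\tag{1.3}$$

**Lemma 1.4.** *If $u\ge0$ vanishes outside $\mathbb D_5\setminus N_n$ and $1\le p<\infty$, then*
$$\Big\|\sum_{j\ge0}u\circ f^j\Big\|_{L^p}\le p\,e^{C(n+1)}\|u\|_{L^p}.$$

*Proof.* Consider the Poincaré series $\Xi(w)=\sum_{j\geq 0}\sum_{f^jz=w}|(f^j)'(z)|^{-2}$.

If $2\le|w|\le17$, the iterated preimages of $B(w,1/4)$ are univalent, pairwise disjoint and uniformly bounded. By Koebe's theorem, $\Xi(w)\le C$. Koebe's theorem also gives $|\nabla\log\Xi|\le C/d(\cdot,Q)$, since $Q$ contains the critical orbit. Integrating along the path in (b), we get $\Xi\le C\,d(\cdot,Q)^{-C}$ on $\mathbb D_2\setminus Q$.

For $z\in\mathbb D_5\setminus N_n$, let $j\le n$ be the first index with $d(f^jz,Q)\ge10^{j-n}$. Then
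$$\Xi(z)\le|(f^j)'(z)|^2\,\Xi(f^jz)\le e^{C(n+1)}.$$

Finally let $S=\sum_{j<J}u\circ f^j$. Telescoping gives $S^p\le p\sum_j(uS^{p-1})\circ f^j$. Hence
$$\|S\|_p^p\le p\int uS^{p-1}\,\Xi\le p\,e^{C(n+1)}\|u\|_p\|S\|_p^{p-1}.$$
Let $J\to\infty$. ∎

## 2. Continuation of $H$ to Hénon maps

**Theorem 2.1.** *There is a universal $L$ with the following property. For every small $\eta>0$ there is $\epsilon_0>0$, independent of $\theta$, and there are continuous maps $Y,V_n:H\to\mathbb C^2$ $(n\ge0)$ and $G:H\to\mathbb C$, holomorphic in $|a|<2\epsilon_0$, such that:*

- (Y1) *$F\circ Y=Y\circ f$, $\ |Y(z)-(fz,z)|\le\eta$, and $|V_0(z)-(2z,1)|\le\eta$.*
- (Y2) *$|z|^2/L\le|G(z)|\le L|z|^{1/2}$.*
- (Y3) *$V_{n+1}(z)$ is within $\eta^{n+1}$ of both $DF(Y(f^nz))V_n(z)$ and $G(z)V_n(fz)$.*
- (Y4) *$L^{-n-1}|G_n|-\eta^{n+1}\le|V_n|\le L^{n+1}$, where $G_n=\prod_{i<n}G\circ f^i$.*

*Moreover, $Y$ is holomorphic on $\operatorname{int}H$, and $Y'(\alpha)\ne0$ if $\alpha\in\operatorname{int}H$.*

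We construct better and better solutions of $F\circ E\approx E\circ g$, where $g$ is holomorphic and quasiconformally conjugate to $f$ near $H$.

### 2.1. Quasiconformal deformations

Let $\mu$ be supported in $\mathbb D_5$, with $\|\mu\|_\infty$ below a small universal constant. Let $h^\mu=z+O(1/z)$ solve $\bar\partial h=\mu\,\partial h$. We use these standard facts [AIM].

- The maps $(h^\mu)^{\pm1}$ are uniformly $\frac12$-Hölder on bounded sets, and $(\partial h^\mu)^{\pm1}$ are bounded in $L^{100}(\mathbb D_5)$.
- Both $h^\mu-z\in L^\infty$ and $(\partial h^\mu)^{\pm1}\in L^{18}(\mathbb D_5)$ depend holomorphically on $\mu$.
- The derivative of $h^\mu$ in the direction $\nu$ is the solution $\dot h^\mu[\nu]$, vanishing at infinity, of $(\bar\partial-\mu\partial)u=\nu\,\partial h^\mu$. It is defined for $\nu\in L^6(\mathbb D_5)$, is holomorphic in $\mu$, and satisfies $\|\dot h^\mu[\nu]\|_\infty\le C\|\nu\|_6$.

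Put $\hat\mu=f^*\mu=(\mu\circ f)\overline{f'}/f'$, $\ h=h^\mu$, $\ \hat h=h^{\hat\mu}$ and $\varphi=\hat h\circ h^{-1}$. The map $\hat h$ is odd, and
$$g:=h\circ f\circ h^{-1}=\varphi^2+h(c_1).$$
If $\hat\mu=\mu$ on $N_n$, then $\varphi$ is conformal on $h(N_n)$. Since $\varphi\circ h=\hat h$, it is then also jointly holomorphic in any parameters on which $\mu$ depends holomorphically.

### 2.2. The induction

Stages are labelled by the integers $k=8,10,13,\dots$, where the successor of $k$ is $k'=\lceil5k/4\rceil\le1.35k$. We choose a large universal integer $\beta$ and a large universal $B$, and then a small $\rho$.

Stage $k$ consists of $\mu$ and $E:h(N_{\beta k})\to\mathbb C^2$. They are holomorphic in $|a|<\rho^{10}(1+1/k)$, with $E$ jointly holomorphic, and they satisfy:

1. $\mu=\sum_{l<k}\nu_l$, summed over earlier stages, where $\|\nu_l\|_\infty\le\rho^{3l/4}$, $\ \nu_l=0$ on $H$, and $\tau_l:=f^*\nu_l-\nu_l$ vanishes on $N_{\beta l'}$.
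2. $|E|\le7-1/k$, and $|F\circ E-E\circ g|\le\rho^k$ on $h(N_{\beta k+1})$.
3. $|(g^k)'|\le e^{Bk}(|E'|+\rho^{k/2})$ on $h(N_{(\beta+3)k})$.

For $k=8$, take $\mu=0$ and $E=(f^9,f^8)$.

Condition 1 alone controls $g$. Adding $\nu_l$ changes $\varphi$ by at most $C\rho^{3l/16}$. Both versions of $\varphi$ are holomorphic on an $e^{-C\beta l}$-neighbourhood of $h(N_{\beta k+1})$. For small $\rho$, Cauchy estimates give $|\varphi'-1|+|\varphi''|\le1/100$ on $h(N_{\beta k+1})$. So on this set
$$|z|^2/C\le|g'(hz)|\le C|z|^{1/2},\qquad|g''|\ge1.\tag{2.1}$$
By Lemma 1.2, there is $C_0$, independent of $\beta$ and $B$, such that:

(2.2) *Along an orbit of length $n$ in this set, any product of factors $|g'|$ that omits a smallest one lies between $e^{-C_0n}$ and $e^{C_0n}$.*

Also $g'(h\alpha)=\lambda$. Indeed, the multiplier corresponding to $s\mu$ is holomorphic in $s$ and has modulus one, so it is constant.

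**Conventions for the step $k\to k'$.** Put $\varepsilon=\rho^k$. In §2, $O(s)$ denotes a quantity bounded by $e^{Ck}s$, where $C$ may depend on $\beta$ and $B$ but not on $k,\rho,\theta$.

The step consists of a bounded number of operations, such as Cauchy estimates or composition with at most $3k$ iterates of $g$. Each may raise the index $n$ of the domain $h(N_n)$ by at most $3k$, and lower the radius in $a$ by $\rho^{10}/(\beta k)$. By (1.2), each shrinking leaves a margin $e^{-Ck}$ in the variables $(\rho^{-10}a,w)$. So $O$-estimates may be differentiated.

We take $\beta$ so large that the final index is less than $\beta k'$, the final radius exceeds $\rho^{10}(1+1/k')$, and (1.3) applies for $l\le k'$.

### Step 1. Reduction to a one-dimensional error

Let $m=k'-k$, and put
$$E^\flat=F^m\circ E=E\circ g^m+O(\varepsilon),\qquad T=(E^\flat)',\qquad e=F\circ E^\flat-E^\flat\circ g=O(\varepsilon).$$
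Up to $O(\varepsilon^2)$, the vectors $e$ and $T\circ g$ are the images of $F\circ E-E\circ g$ and $E'\circ g$ under the matrix $DF^m(E\circ g)$. Its determinant is $a^m$, and $|a|^m\le\varepsilon$. This gives the first of the following estimates, and differentiating $e$ gives the second:
$$\det(T\circ g,e)=O(\varepsilon^2),\qquad DF(E^\flat)\,T=g'\cdot T\circ g+O(\varepsilon).\tag{2.3}$$
Condition 3 gives
$$|(g^{k'})'|\le e^{Bk}|T|+O(\varepsilon^{1/2}).\tag{2.4}$$

*Disks around the precritical points.* Let $b_l=h(c_{-l})$ for $0\le l\le k'$. By (1.1), these points and $h(c_1)$ are $e^{-Ck}$-separated, and $1/(g^l)'(b_l)=O(1)$.

Take $\delta=e^{-Ck}$ with $C$ large. For $t\le4$, let $D_l(t)$ be the univalent pullback of $B(b_0,t\delta)$ under $g^l$ that contains $b_l$. The disks $D_l(4)$ lie in $h(N_{\beta k'})$, are pairwise disjoint, and miss $g(D_0(4))$. By (1.3), a point $w$ of our domain lies in $D_l(t)$ exactly when $|g^lw-b_0|<t\delta$.

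By (2.1), (2.2) and (2.4), we have $1/|T\circ g|=O(1)$ on
$$\{(a,w):\ w\in h(N_n),\ \ |g^lw-b_0|>\delta/8\ \text{ for }1\le l\le k'\}.$$
This set is pseudoconvex. Indeed, the complement of $\{w\in h(N_n)\}$ is a union of holomorphic graphs over the $a$-disk, and the other conditions are lower bounds on moduli of holomorphic functions.

By (R4) there is a holomorphic $\ell$ with $\ell\cdot(T\circ g)=1$. After shrinking, $\ell=O(1)$ outside $\bigcup_{l\ge1}D_l(1/4)$. Put $u=\ell\cdot e=O(\varepsilon)$. By (2.3),
$$e=u\cdot T\circ g+O(\varepsilon^2).$$

*Local solutions.* Let $A_l=D_l(3)\setminus\overline{D_l(1/4)}$. Define functions $v_l$ on $A_l$ and maps $\xi_l:D_l(3)\to\mathbb C^2$ by $v_{k'}=0$, $\xi_{k'}=0$ and, for $l=k',\dots,1$,
$$v_{l-1}\circ g=g'v_l+u,\qquad\xi_{l-1}\circ g=DF(E^\flat)\,\xi_l+e.$$
All of these are $O(\varepsilon)$. By (2.3) and induction, $\xi_l=v_lT+O(\varepsilon^2)$ on $A_l$.

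*Patching.* A holomorphic function on $A_l$ has a principal part, given by a Cauchy integral. The principal part is holomorphic outside the inner disk, and subtracting it makes the function extend over that disk. It depends holomorphically on $a$, and it obeys the same $O$-estimate outside a slightly larger disk.

Let $v$ be the sum of the principal parts of the $v_l$. Then $v-v_l$ extends over $D_l(3)$. Hence the principal parts of $vT$ are $O(\varepsilon^2)$. The same is true of
$$\omega^0=u+g'v-v\circ g.$$
Indeed, on $A_l$ with $l\ge1$ we have $\omega^0=g'(v-v_l)-(v-v_{l-1})\circ g$, which extends over the disk. On $A_0$, the terms $u$, $v\circ g$ and $g'(v-v_0)$ extend over $D_0(3)$. By (2.3) the remaining term is
$$g'v_0=\ell\cdot DF(E^\flat)\xi_0+O(\varepsilon^2),$$
and $\ell\cdot DF(E^\flat)\xi_0$ is holomorphic on $D_0(3)$.

Subtract the principal parts from $vT$ and $\omega^0$. We obtain $\xi=O(\varepsilon)$ and $\omega=O(\varepsilon)$, holomorphic on the whole domain, with
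$$e+DF(E^\flat)\xi-\xi\circ g-\omega\cdot T\circ g=O(\varepsilon^2).$$
This holds outside the disks $D_l(1)$ by (2.3), and inside them by the maximum principle. Therefore $\tilde E=E^\flat+\xi$ satisfies
$$F\circ\tilde E=\tilde E\circ(g+\omega)+O(\varepsilon^2).\tag{2.5}$$

### Step 2. Realizing $\omega$ by a deformation, up to a constant

This is an infinitesimal pullback argument, in the spirit of [ALM]. The function $\psi=(\omega-\omega(b_0))/(2\varphi)$ is holomorphic and $O(\varepsilon)$ on the current domain $h(N_n)$. We want to change $\varphi$ by $\psi$.

Suppose that $\tau=f^*\nu-\nu$ vanishes on $N_{n+1}$. Differentiating $\varphi\circ h=\hat h$ in the direction $\nu$ gives, on that set,
$$\dot\varphi\circ h=\dot h^{\hat\mu}[\tau]+\mathcal T\nu,\qquad\mathcal T\nu:=\dot h^{\hat\mu}[\nu]-(\varphi'\circ h)\,\dot h^\mu[\nu].\tag{2.6}$$

*Splitting $\mathcal T$.* If $\mu'=\hat\mu$ on $N_j$, define on $N_j$
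$$W(\mu')\nu=\frac{\partial\hat h}{\partial h^{\mu'}}\;\dot h^{\mu'}[\nu].$$
The first factor is the derivative of the conformal map $\hat h\circ(h^{\mu'})^{-1}$, evaluated at $h^{\mu'}$. Hence $W(\mu')\nu$ is holomorphic in $\mu'$ and bounded by $e^{Cj}\|\nu\|_6$ on $N_{j+1}$. Moreover $(\bar\partial-\hat\mu\partial)W(\mu')\nu=\nu\,\partial\hat h$, which does not depend on $\mu'$.

Since $\mu=\hat\mu-\sum_{l<k}\tau_l$, we have $\mathcal T=W(\hat\mu)-W(\mu)=\sum_{l<k}\mathcal T_l$, where
$$\mathcal T_l=W\Big(\hat\mu-\sum_{i<l}\tau_i\Big)-W\Big(\hat\mu-\sum_{i\le l}\tau_i\Big).$$
On $N_{\beta l'+1}$, the function $\mathcal T_l\nu$ is therefore a holomorphic function of $\hat h$. By the Schwarz lemma in $\mu'$, it is bounded there by $e^{Cl}\rho^{3l/4}\|\nu\|_6$.

*Solving the linear equation.* Choose cutoffs $\chi_j$ supported in $N_j$, equal to $1$ on $N_{j+1}$, with $|\nabla\chi_j|\le C10^j$. For a bounded function $\Psi$ on $N_j$ put
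$$R_j\Psi=\Psi\,(\bar\partial\chi_j-\hat\mu\,\partial\chi_j)/\partial\hat h.$$
It vanishes on $N_{j+1}$, and $\|R_j\Psi\|_{18}\le e^{Cj}\|\Psi\|_\infty$. If $\Psi$ is a holomorphic function of $\hat h$, then $\dot h^{\hat\mu}[R_j\Psi]=\chi_j\Psi$.

Put $\mathcal S\tau=-\sum_{j\ge0}(f^j)^*\tau$, so that $f^*\mathcal S\tau-\mathcal S\tau=\tau$. By Lemma 1.4, the operator $\sum_l\mathcal SR_{\beta l'+1}\mathcal T_l$ on $L^{18}(\mathbb D_5)$ has norm at most $\sum_le^{Cl}\rho^{3l/4}<1/2$. A Neumann series therefore solves
$$\nu^0=\mathcal S\tau^0,\qquad\tau^0=R_n(\psi\circ h)-\sum_{l<k}R_{\beta l'+1}\mathcal T_l\nu^0,$$
holomorphically in $a$, with $\|\tau^0\|_{18}=O(\varepsilon)$. On $N_{n+1}$ we have $\tau^0=0$ and $\dot h^{\hat\mu}[\tau^0]+\mathcal T\nu^0=\psi\circ h$.

*Truncation.* The coefficient $\nu^0$ may be unbounded. Expand $\tau^0$ in powers of $a$ and shrink the $a$-disk. Then $\tau^0(z)$ is holomorphic in $a$ for almost every $z$, and $\tau^*=\sup_a|\tau^0|$ has $L^{18}$ norm $O(\varepsilon)$. By Lemma 1.4, so does $S^*=\sum_j\tau^*\circ f^j$. Define
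$$\tau=\tau^0\,\mathbf 1_{\{S^*\le\varepsilon^{3/4}\}},\qquad\nu_k=\mathcal S\tau.$$
Summing along an orbit from its first entry into $\{S^*\le\varepsilon^{3/4}\}$ gives $|\nu_k|\le\varepsilon^{3/4}$. The coefficient $\nu_k$ is holomorphic in $a$ and vanishes on $H$. Also
$$\|\tau-\tau^0\|_6\le\varepsilon^{-3/2}\|S^*\|_{18}^3=O(\varepsilon^{3/2}),$$
so $\|\nu_k-\nu^0\|_6=O(\varepsilon^{3/2})$ by Lemma 1.4.

Let $\tilde\mu=\mu+\nu_k$, with associated maps $\tilde h,\tilde\varphi,\tilde g$. Condition 1 holds at stage $k'$. By (2.6) and Taylor's formula, whose remainder is $O(\|\nu_k\|_\infty^2)$, we have $\tilde\varphi=\varphi+\psi+O(\varepsilon^{3/2})$. Hence $g+\omega=\tilde g+t+O(\varepsilon^{3/2})$ for a constant $t=t(a)=O(\varepsilon^{3/4})$. By (2.5),
$$F\circ\tilde E=\tilde E\circ(\tilde g+t)+O(\varepsilon^{3/2}).\tag{2.7}$$

### Step 3. The constant is negligible

Here we use that $F$ and $\tilde g$ share the multiplier $\lambda$. Let $X$ be the second coordinate of $\tilde E$, and let $g_t=\tilde g+t$. By (2.7),
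$$X\circ g_t\circ g_t-(X\circ g_t)^2-c(a)+aX=O(\varepsilon^{3/2}).\tag{2.8}$$
At the point $\tilde h(\alpha)$ write $X=x_*+d$, $X'=p$, $X''=q$ and $\tilde g''=b$. Put $\lambda'=a/\lambda$.

At this point $\tilde E'=(\lambda p,p)+O(\varepsilon^{3/4})$, so (2.4) gives $1/p=O(1)$. The first derivative of (2.8) then gives $d=O(\varepsilon^{3/4})$. Evaluate (2.8) and its first two derivatives at $\tilde h(\alpha)$, and cancel the factors $1-\lambda'$ and $\lambda$ in the first two equations:
$$\begin{aligned}(1-\lambda)d+pt&=O(\varepsilon^{3/2}),\\ \big[q(\lambda^2-\lambda')+pb-2p^2\big]t-2pd&=O(\varepsilon^{3/2}),\\ (\lambda^2-\lambda')\big[q\lambda(\lambda-1)+pb\big]-2p^2\lambda^2&=O(\varepsilon^{3/4}).\end{aligned}$$
Multiply these by $2p\lambda$, $\lambda(1-\lambda)$ and $t$ respectively, and add. The result is
$$pb(\lambda-\lambda')\,t=O(\varepsilon^{3/2}).$$
Since $|b|\ge1$, we get $t=O(\varepsilon^{3/2})$. No division by $1-\lambda$ occurred, so this is uniform in $\theta$.

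Thus $F\circ\tilde E-\tilde E\circ\tilde g=O(\varepsilon^{3/2})$. Since $k'\le1.35k$ and $\tilde E=E\circ g^m+O(\varepsilon)$, condition 2 holds at stage $k'$ for small $\rho$.

### Step 4. Condition 3

By (2.4),
$$|(\tilde g^{k'})'|\le e^{Bk}|\tilde E'|+O(\varepsilon^{1/2}).\tag{2.9}$$
Let $w\in\tilde h(N_{(\beta+3)k'})$, and let $l<2k'$ minimize $|\tilde g'(\tilde g^lw)|$.

If $l\ge k'$, then $|(\tilde g^{k'})'(w)|\ge e^{-2C_0k'}$ by (2.2). So (2.9) gives $|(\tilde g^{k'})'(w)|\le2e^{Bk}|\tilde E'(w)|$.

If $l<k'$, the same argument at $\tilde g^{l+1}w$ gives $|\tilde E'(\tilde g^{l+1}w)|\ge\frac12e^{-Bk-2C_0k'}$. Differentiating $F^{l+1}\circ\tilde E=\tilde E\circ\tilde g^{l+1}+O(\varepsilon^{3/2})$, we find
$$|(\tilde g^{l+1})'(w)|\le2e^{Bk+2C_0k'}\big(16^{k'}|\tilde E'(w)|+O(\varepsilon^{3/2})\big).$$

In both cases $|(\tilde g^{k'})'(w)|\le e^{Bk+C_1k'}(|\tilde E'(w)|+\rho^{k'/2})$, with $C_1$ independent of $B$. The choice $B=5C_1$ closes the induction.

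### 2.3. Proof of Theorem 2.1

Write $h_k,g_k,E_k$ for the data of stage $k$. Let $h=\lim h_k$ and $G=\lim g_k'\circ h$ on $H$. The errors at stage $k$ are $O(\rho^{3k/4})$.

Put $E_{(n)}=E_k\circ g_k^{n-k}$ for $k\le n<k'$. For $n<8$ put $E_{(n)}=(f^{n+1},f^n)$ and $k=8$. On an $e^{-Ck}$-neighbourhood of $h(H)$, the map $E_{(n+1)}$ is within $O(\rho^k)$ of both $F\circ E_{(n)}$ and $E_{(n)}\circ g_k$. Define
$$Y=\lim_nE_{(n)}\circ h\circ(f|_H)^{-n},\qquad V_n=E'_{(n)}\circ h,\qquad\eta=\rho^{1/3},\qquad 2\epsilon_0\le\rho^{10}.$$
Since $n+1\le1.35k$, every error $O(\rho^{k/2})$ is at most $\eta^{n+1}/2$ for small $\rho$. So the limit exists uniformly, and (Y1) and (Y3) hold. Property (Y2) follows from (2.1). Property (Y4) follows from condition 3 and a Cauchy estimate.

Since $\mu=0$ on $H$, the maps $h$ and $Y$ are holomorphic on $\operatorname{int}H$. If $\alpha$ is an interior point, then $Y'(\alpha)=h'(\alpha)\lim\lambda^{-n}V_n(\alpha)$. This is nonzero by (Y1) and (Y3), because $G(\alpha)=\lambda$. ∎

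## 3. Stable and unstable curves near the critical orbit

From now on $O(\cdot)$ has its usual meaning. We enlarge the universal constant $L$ finitely many times. We then choose universal constants $r,\eta,\epsilon_0$, in this order, each sufficiently small in terms of the previous ones. Throughout, $|a|<\epsilon_0$. Put
$$r_i=r^{i+10},\qquad\gamma_j=(x_j,y_j)=Y(c_j),\qquad A_n=G_n(c_{-n}).$$
By (1.1) and (Y2), $L^{-n}\le|A_n|\le L^n$.

### 3.1. Charts

Call $z\in P$ *regular up to time $n\le\infty$* if $|f^iz|\ge10^{-5(i+1)}$ for $0\le i<n$. For such $z$, Lemma 1.2, (Y2) and (Y4) show that $V_i=V_i(z)$ satisfies $L^{-i-1}\le|V_i|\le L^{i+1}$ for $i\le n$.

By (R4) on the $a$-disk, there are vectors $W_i$, holomorphic in $a$, with $\det(V_i,W_i)=1$ and $|W_i|\le L^{i+1}$. Define charts on $\mathbb D_2^2$ by
$$\Phi_i(s,t)=Y(f^iz)+r_i^2\,sV_i+r_i^3\,tW_i.$$
The map $\Phi_{i+1}^{-1}F\Phi_i$ fixes $0$. By (Y3), its $C^1$ distance from $(s,t)\mapsto(r^{-2}s,\,ar^{-3}t)$ is at most
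$$Cr^{-3}L^{3i+4}\big(r_i+\eta^{i+1}/r_i\big)\le r_i^{1/2}.$$
The usual cone and graph transform arguments give the following, holomorphically in $a$.

- **(H1)** Derivatives map the cone $|t|\le2|s|$ into $|t|\le|s|$, and multiply $s$ by $r^{-2}(1+O(r_i^{1/2}))$ there. Consequently, if $|w_0-V_0|\le r^{19}$ and $w_{i+1}=DF(p_i)w_i$, with $p_i$ any point of the $i$-th chart, then $w_i$ lies in the latter cone and $|w_i-V_i|\le|V_i|/10$.
- **(H2)** Call a graph $t=t(s)$ over $\mathbb D$ *horizontal* if $|t|,|t'|\le1$. The image of a horizontal graph contains a horizontal graph in the next chart.
- **(H3)** If $n=\infty$, the points that stay in all the $\Phi_i(\mathbb D^2)$ form a graph $s=s(t)$ through $0$, of slope at most $1/2$. Along their orbits, $|t|$ shrinks by a factor $r^4$ or better at each step.

Since $F$ is quadratic, $F(p)-F(p')=DF(\frac{p+p'}2)(p-p')$. So (H1) also applies to differences of orbits.

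If $z=c_{j+1}$, then (Y1) shows how the first chart is entered:
$$\Phi_0^{-1}F(x_j+r^{20}s,\,y)=(s,0)+O(r^9)\qquad(|s|<3/2,\ |y|<4).\tag{3.1}$$
At $s=0$ the left side is $O(\epsilon_0r^{-30})$.

### 3.2. Stable curves

Call $j\ge0$ *regular* if $c_{j+1}$ is regular for all time. Pulling back the graph of (H3) by (3.1) gives a curve through $\gamma_j$,
$$\Sigma_j=\{x=s_j(y),\ |y|<4\}\subset K^+,$$
holomorphic in $a$. It satisfies $|s_j-x_j|\le\eta$ and
$$|F^{i+1}p-\gamma_{j+i+1}|\le r_i^4\qquad(p\in\Sigma_j,\ i\ge0).\tag{3.2}$$
By (H1), the $i$-th iterate of the vector $(1,0)$ at $\gamma_j$ has norm at least $L^{-i}/2$. So any vector at $\gamma_j$ whose iterates are $O(r^i)$ is tangent to $\Sigma_j$.

**Lemma 3.1.** *If $j,j'$ are regular and $|x_j-x_{j'}|\le r^{21}$, then $\sup|s_{j'}-s_j|\le2\inf|s_{j'}-s_j|$.*

*Proof.* Let $\delta\ge\delta'$ be the horizontal distances between the curves at two heights, with $\delta>0$. Let $i$ be the last index with $\delta\le r_i^2/2$.

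By (H1), both pairs of points stay in the charts of $c_{j+1}$ up to the $i$-th. There their separations are $\delta|V_i|$ and $\delta'|V_i|$, up to relative errors $1/10$. By (3.2), these separations differ by at most $4r_i^4\le\delta|V_i|/10$. Hence $\delta'\ge\delta/2$. ∎

We need regular returns of the critical point. Given $q_0\ge1$, choose $q\ge q_0$ minimizing $20^q|c_q|$; this is possible by (1.1). Then $|c_q|\le|c_{q_0}|$ and $|c_{q+i}|\ge20^{-i}|c_q|$. With (1.1), this gives $|c_{q+i}|\ge200^{-i}$ for $i\ge1$.

By (R2), there is therefore an infinite set $\mathcal Q$ of such $q$ along which $c_q\to0$. Every $j\in\mathcal Q\cup\{0\}$ is regular. For such $j$, the index $j+q$ is regular for all large $q\in\mathcal Q$. Indeed, $|c_{j+q+i}|\ge200^{-2i}$ for $i\ge j$, and $c_{j+q+i}\to c_{j+i}$ for $i<j$.

By continuity, $\gamma_{i+q}\to\gamma_i$ along $\mathcal Q$ for every $i\in\mathbb Z$. It follows that, for each fixed $q\geq 1$,
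$$M_q:=\sup_{i\in\mathbb Z}|\gamma_{i+q}-\gamma_i|=\limsup_{i\to+\infty}|\gamma_{i+q}-\gamma_i|.\tag{3.3}$$

**Lemma 3.2.** *We have $V_n(c_{-n})=A_n\big((0,1)+O(\eta)\big)$, and $|V_{n-j}(c_{-n})|\le5L^j|A_n|$ for $0\le j\le n$. There are vectors $v_j$ $(j\in\mathbb Z)$ with $DF(\gamma_j)v_j=v_{j+1}$ and*
$$v_0=(0,1)+O(\eta),\qquad|v_j|=O(\eta^j),\qquad|v_{-j}|\le5L^j\qquad(j\ge1).$$
*In particular $v_j$ is tangent to $\Sigma_j$ for regular $j$. Finally, $M_q>0$ for all $q\ge1$.*

*Proof.* Put $U_{n,j}=V_{n+j}(c_{-n})/A_n$ for $n\ge\max(0,-j)$. By (Y3),
$$|U_{n+1,j}-U_{n,j}|\le\eta^{n+j+1}L^{n+1}.$$
Let $v_j=\lim_nU_{n,j}$. These vectors form an orbit of $DF$, by (Y3). The estimates follow from the initial terms. We have $|U_{j,-j}|\le4L^j$ and $U_{0,0}=V_0(0)$. For $j\geq1$ we have $|U_{0,j}|=|V_j(0)|\le\eta^j$, because $G(0)=0$.

Suppose $M_q=0$, so that $\gamma_0$ is periodic. The lower bound on the iterates of $(1,0)$ shows that $M=DF^q(\gamma_0)$ has an eigenvalue of modulus at least $L^{-q}$. The other has modulus at most $(|a|L)^q$. By its decay, $v_0$ is an eigenvector for the small eigenvalue. Projecting $v_0=M^iv_{-iq}$ onto that eigenspace gives $|v_0|\le C(|a|L^2)^{iq}\to0$, a contradiction. ∎

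By (3.2) and (3.3), $\Sigma_q\ne\Sigma_0$ for $q\in\mathcal Q$. With Lemma 3.1, this shows that for large $q\in\mathcal Q$
$$\delta_q(a):=s_q(y_0)-x_0\quad\text{has no zero in the full disk }|a|<\epsilon_0.\tag{3.4}$$
Also $\sup|s_q-s_0|\le2|\delta_q|$, and $\delta_q\to0$.

The next lemma shows that these curves are exposed, in the terminology of [BD].

**Lemma 3.3.** *If $a\ne0$ and $j\in\mathcal Q$, then no holomorphic disk contained in $K^+$ crosses $\Sigma_j$ transversally.*

*Proof.* Suppose that $D$ does, at a point $p$. The iterates of $F$ are uniformly bounded on $D$ near $p$, hence uniformly Lipschitz there.

Let $q\to\infty$ in $\mathcal Q$, and put $m_q=\sup|s_{j+q}-s_j|$. By Lemma 3.1,
$$m_q\le2|x_{j+q}-s_j(y_{j+q})|\to0.$$
The disk $D$ meets $\Sigma_{j+q}$ within $O(m_q)$ of $p$. So $M_q=O(m_q)$, by (3.2) and (3.3).

Along a subsequence, $(\gamma_{i+q}-\gamma_i)/M_q$ converges for every $i\in\mathbb Z$. The limit $(u_i)$ is a bounded orbit of $DF$. Then
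$$\det(u_j,v_j)=a^n\det(u_{j-n},v_{j-n})\to0\qquad(n\to\infty).$$
So $u_j$ is tangent to $\Sigma_j$. This gives $x_{j+q}-s_j(y_{j+q})=o(M_q)$. Hence $m_q=o(M_q)$, a contradiction. ∎

### 3.3. Unstable curves

Call $n$ *good* if $|c_{-n-1+i}|\ge200^{-i-1}$ for $0\le i\le n$. Then $c_{-n}$ is regular up to time $n$.

The point $c_{-j}$ prevents at most $\ell_j=\log^+(1/|c_{-j}|)/\log200$ integers from being good, all within $\ell_j+1$ of $j$. By Lemma 1.3, $\ell_j=o(j)$. By Lemma 1.2, the sum of the $\ell_j$ over a window of length $W$ in $[1,N]$ is at most
$$W\log10/\log200+o(N)\le W/2+o(N).$$
So there are infinitely many good integers, and consecutive ones $n<n'$ satisfy $n'-n=o(n)$. The same two lemmas and (Y2) then give
$$n'-n=o(n),\qquad\log|A_{n'}/A_n|=o(n).\tag{3.5}$$

**Lemma 3.4.** *For every large good $n$ and $0<|a|<\epsilon_0$, the unstable manifold of a holomorphically varying saddle contains a graph $x=\Gamma_n(y)$ over $|y-y_0|<r_n^3$. The function $\Gamma_n$ is uniformly bounded and holomorphic in $a$. With $d_n=\Gamma_n(y_0)-x_0$,*
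$$|d_n|\asymp\frac{|a|^{n+1}}{|A_n|},\qquad|\Gamma_n'(y_0)-s_0'(y_0)|\le|a|^{0.9n},\qquad|\Gamma_n''(y_0)-2|\le\tfrac14.$$

*Proof.* **Construction.** By Lemma 1.1(a), the point $w_0=-c_{-n-1}$ is at distance at least $\kappa/200$ from the orbit of $0$. The pairs $(\lambda,w_0)\in\partial\mathbb D\times\overline{\mathbb D}_2$ with this property form a compact set.

For each such pair, let $\mathcal P$ be the Poincaré function of a repelling periodic point of $f$. It is a covering over the complement of the postcritical set, so it has a local inverse near $w_0$. The map $(f\circ\mathcal P,\mathcal P)$ continues holomorphically, for nearby $\lambda$ and small $a$, to a parametrization of the unstable manifold of a saddle.

By compactness, for universal $r$ and $\epsilon_0$, some unstable manifold contains a graph $y=U(x)$ over $|x-c_{-n}|<r$. It is holomorphic in $a$, and $\eta$-close to the branch of $f^{-1}$ sending $c_{-n}$ to $-c_{-n-1}$.

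Use the charts of $z=c_{-n}$. By (3.1) and (H2), the image of this graph under $F^{n+1}$ contains a horizontal graph in the $n$-th chart. By Lemma 3.2, $V_n$ is almost parallel to the $y$-axis. So this horizontal graph contains the required graph $x=\Gamma_n(y)$.

Let $p_{-1},\dots,p_n$ be the orbit ending at $p_n=(\Gamma_n(y_0),y_0)$. Put $u_i=p_i-\gamma_{i-n}$, so that $u_n=(d_n,0)$.

**Distance.** We have $u_{i+1}=DF(\frac{p_i+\gamma_{i-n}}2)u_i$. Let $w_i$ be the images of $w_{-1}=(1,0)$ under the same matrices. They have determinant $a$, so
$$\det(w_i,u_i)=a^{i+1}(u_{-1})_y.$$
Here $(u_{-1})_y$ is close to $-2c_{-n-1}$, so its modulus lies in $[1/200,4]$. By (H1) and Lemma 3.2, $|(w_n)_y|\asymp|A_n|$. Taking $i=n$ gives the estimate for $d_n$.

In the $n$-th chart, $u_n$ satisfies $|t|>2|s|$. By (H1), so does $u_i$ for every $0\le i\le n$. Since $w_i$ lies in the cone $|t|\le|s|$, the $t$-coordinate of $u_i$ is $O(r_i^{-3}|\det(w_i,u_i)|)$. Therefore
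$$|u_i|\le r_i^{-2}|a|^{i+1}.$$

**Slope.** Parametrize the initial graph by $x$. Let $\xi_i$ be the velocity of its image at $p_i$. By (H1), $|\xi_i-V_i|\le|V_i|/10$ for $i\geq 0$. We have
$$\det(v_{i+1-n},\xi_{i+1})=a\det(v_{i-n},\xi_i)+O\big(|u_i|\,|v_{i+1-n}|\,|\xi_i|\big).$$
Summing gives $|\det(v_0,\xi_n)|\le|a|^nr^{-3n}$ for large $n$. Now $v_0$ is tangent to $\Sigma_0$, and $|(\xi_n)_y|\asymp|A_n|$. So the two slopes differ by at most $|a|^nr^{-4n}\le|a|^{0.9n}$.

**Curvature.** Let $\chi_i=\det(\xi_i,\xi_i')$, where $\xi_i'$ is the acceleration. Direct differentiation gives
$$\chi_{i+1}=a\chi_i-2(\xi_i)_x^3,\qquad\Gamma_n''(y_0)=-\chi_n/(\xi_n)_y^3,\qquad(\xi_n)_y=(\xi_{n-1})_x.$$
We have $\chi_{-1}=O(1)$, and $|\xi_{n-j}|=O(L^j|A_n|)$ by Lemma 3.2. Hence
$$\Gamma_n''(y_0)=2+O\Big(\sum_{j\ge2}|a|^{j-1}L^{3j}\Big)=2+O(\epsilon_0).\qquad∎$$

## 4. Proofs of the theorems

### Proof of Theorem A

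Fix $a_0$ with $0<|a_0|<\epsilon_0$. We find a tangency arbitrarily near $a_0$, and then show that it contradicts stability.

**Matching scales.** Along good $n$, the numbers $\log|d_n(a_0)|$ tend to $-\infty$. By Lemma 3.4 and (3.5), their consecutive differences are $o(n)$. So for $q\to\infty$ in $\mathcal Q$ we can choose good $n=n(q)\to\infty$ with
$$\log|d_n(a_0)/\delta_q(a_0)|=o(n).$$

By (3.4), the functions $\frac1n\log|A_n\delta_q|$ are harmonic on the full disk $|a|<\epsilon_0$. They are bounded above and converge at $a_0$. By Harnack's theorem, a subsequence converges to a harmonic function $u$ on this disk. Thus
$$\tfrac1n\log|d_n/\delta_q|\longrightarrow\log|a|-u(a)$$
locally uniformly on the punctured disk.

The limit vanishes at $a_0$. It is not constant, because $u$ is harmonic at $0$. After moving $a_0$ slightly along its zero set, we may assume that its gradient at $a_0$ is nonzero.

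On a small disk $\mathcal U$ about $a_0$, suitable branches $\psi_n$ of $\frac1n\log(d_n/\delta_q)$ then converge to a univalent $\psi$ with $\psi(a_0)=0$. Shrinking $\mathcal U$, we also have $|a|^{1.2n}\le|\delta_q|\le|a|^{0.8n}$ there for large $n$.

**A tangency.** For $a\in\mathcal U$ put $R=\Gamma_n-s_q$. By Lemmas 3.1 and 3.4 and Cauchy estimates,
$$R(y_0)=d_n-\delta_q,\qquad R'(y_0)=O(|a|^{0.8n}),\qquad|R''-2|\le1\ \text{ on }|y-y_0|\le r_n^{10}.$$
So $R$ has a unique critical point in this disk, and it is nondegenerate. The critical value is holomorphic in $a$ and equals
$$\Delta(a)=d_n-\delta_q+O(|a|^{1.6n})=\delta_q\big(e^{n\psi_n}-1+o(1)\big).$$
Let $a_n\to a_0$ be the zero of $\psi_n$. Then $(\Delta/\delta_q)(a_n+\zeta/n)\to e^{\psi'(a_0)\zeta}-1$ locally uniformly in $\zeta$. By Hurwitz's theorem, $\Delta$ has a simple zero $a_*$ arbitrarily close to $a_0$.

**Instability.** Fix these $n$ and $q$, and write $a=a_*+b^2$. Identify the unstable manifold containing $\Gamma_n$ with $\mathbb C$, holomorphically in $a$. Let $\mathcal K_a\subset\mathbb C$ be the closed set corresponding to $K^+$.

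Near the tangency, $\Gamma_n$ meets $\Sigma_q$ at two points $\zeta(\pm b)\in\mathbb C$, with $\zeta$ holomorphic in $b$. For small $b\ne0$ these intersections are distinct and transverse. By Lemma 3.3, $\zeta(b)\in\partial\mathcal K_{a_*+b^2}$.

Suppose that the family is weakly $J^*$-stable near $a_*$. By (R3), there is a holomorphic motion $m_a$ of $\mathbb C$, based at $a_*$, with $m_a(\mathcal K_{a_*})=\mathcal K_a$. The function
$$b\mapsto\zeta(b)-m_{a_*+b^2}(\zeta(0))$$
vanishes at $0$. It is not identically zero, since $\zeta(b)\ne\zeta(-b)$.

By Rouché's theorem, every $\zeta'\ne\zeta(0)$ near $\zeta(0)$ satisfies $m_{a_*+b^2}(\zeta')=\zeta(b)$ for some small $b\ne0$. Hence $\zeta'\in\partial\mathcal K_{a_*}$. But the boundary of a closed set cannot contain a punctured disk.

So the family is not weakly $J^*$-stable at $a_*$. Such parameters are dense in the punctured disk, and stability is an open condition. This proves Theorem A. ∎

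### Proof of Theorem C

Let $Z$ be the Siegel disk of $f$. Its boundary lies in the closure of the critical orbit, hence in $Q$. By Lemma 1.1(b), $\overline Z\subset Q$. So $\overline Z\subset H$.

Compose $Y$ with the linearizing homeomorphism $\overline{\mathbb D}\to\overline Z$. We obtain a continuous map $\Psi:\overline{\mathbb D}\to\mathbb C^2$, holomorphic in $\mathbb D$, with
$$F\circ\Psi(\zeta)=\Psi(\lambda\zeta),\qquad\Psi'(0)\ne0.$$
The point $\Psi(0)$ is fixed with eigenvalue $\lambda$, so it is $(x_*,x_*)$.

Suppose $\Psi(\zeta)=\Psi(\zeta')$. Then $\Psi(t\zeta)=\Psi(t\zeta')$ for $t=\lambda^n$, hence for $|t|=1$, hence for $|t|\le1$. Differentiating at $t=0$ gives $\zeta=\zeta'$. So $\Psi$ is injective on $\overline{\mathbb D}$.

It remains to show that $\Psi(\mathbb D)$ is the whole Siegel disk, that is, that $\Psi$ does not extend holomorphically to a larger disk. Suppose it does. By equivariance, $\Psi'$ has no zero on the unit circle. Since $0\in\partial Z$, we have $\gamma_0\in\Psi(\partial\mathbb D)$. So $\Psi'$ provides a vector at $\gamma_0$ whose two-sided orbit is bounded and bounded away from $0$. As in Lemma 3.3, this vector is parallel to $v_0$. But the forward iterates of $v_0$ tend to $0$, a contradiction. ∎

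## References

- [AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.
- [ALM] A. Avila, M. Lyubich, W. de Melo, Regular or stochastic dynamics in real analytic families of unimodal maps, Invent. Math. 154 (2003).
- [BD] P. Berger, R. Dujardin, On stability and hyperbolicity for polynomial automorphisms of $\mathbb C^2$, arXiv:1409.4449.
- [D] D. Dudko, On the MLC conjecture and the renormalization theory in complex dynamics, arXiv:2512.24171.
- [DL] D. Dudko, M. Lyubich, Uniform a priori bounds for neutral renormalization, arXiv:2210.09280.
- [DLim] D. Dudko, W. R. Lim, Uniform bounds for bubbles of neutral quadratic polynomials, arXiv:2609.15500.
- [DPU] M. Denker, F. Przytycki, M. Urbański, On the transfer operator for rational functions on the Riemann sphere, Ergodic Theory Dynam. Systems 16 (1996).
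- [DuL] R. Dujardin, M. Lyubich, Stability and bifurcations for dissipative polynomial automorphisms of $\mathbb C^2$, Invent. Math. 200 (2015).
- [GRY] D. Gaidashev, R. Radu, M. Yampolsky, Renormalization and Siegel disks for complex Hénon maps, arXiv:1604.07069.
- [LM] M. Lyubich, M. Martens, Renormalization in the Hénon family, II: the heteroclinic web, Invent. Math. 186 (2011).
- [M] R. Mañé, On a theorem of Fatou, Bol. Soc. Brasil. Mat. 24 (1993).
- [PZ] C. L. Petersen, S. Zakeri, On the Julia set of a typical quadratic polynomial with a Siegel disk, Ann. of Math. 159 (2004).
- [RT] R. Radu, R. Tanase, A structure theorem for semi-parabolic Hénon maps, arXiv:1411.3824.
- [S] H. Skoda, Application des techniques $L^2$ à la théorie des idéaux d'une algèbre de fonctions holomorphes avec poids, Ann. Sci. École Norm. Sup. 5 (1972).
- [YY] M. Yampolsky, J. Yang, Structural instability of semi-Siegel Hénon maps, arXiv:1908.06465.
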